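\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\indc}{\mathbf{1}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
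\DeclareMathOperator{\Av}{Av}

\title{Motion by mean curvature with a Green--Kubo mobility\\ for the Glauber dynamics of gradient interface models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the hydrodynamic limit for the heat-bath and Metropolis dynamics of the uniformly convex $\nabla\phi$ interface model, and for all reversible single-site dynamics comparable to them, in every dimension $d\geq2$. Unlike the Langevin dynamics, these models do not in general satisfy the gradient condition. In a weak external field, the rescaled interface converges to a forced anisotropic mean curvature flow whose mobility depends on the slope and is given by the Green--Kubo formula. This confirms Spohn's prediction for these models, including the Einstein relation. The main step is a classification of the stationary closed forms of the massless Gibbs measures, obtained by observing the interface through a Gaussian noise of large variance.
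\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of the results}

In the $\nabla\phi$ model, an interface is the graph of a real-valued function $\phi$ on a $d$-dimensional lattice, with energy
\begin{equation}\label{e.H}
H(\phi):=\sum_x\sum_{i=1}^dV(\nabla_i\phi(x)),\qquad \nabla_i\phi(x):=\phi(x+e_i)-\phi(x).
\end{equation}
We assume throughout that $d\geq2$, that $V\in C^2(\R)$ is even with $V(0)=0$, and that
\begin{equation}\label{e.V}
0<c_-\leq V''\leq c_+<\infty.
\end{equation}
To each slope $p\in\R^d$ correspond an ergodic gradient Gibbs measure $\mu_p$ and a surface tension $\sigma(p)$; see Section~\ref{s.gibbs}.

In 1993, Spohn~\cite{Spohn} predicted the macroscopic motion of such an interface under a local reversible dynamics which does not conserve the volume. On the diffusive scale, and in a weak field of strength $\lambda$, the height should solve
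\begin{equation}\label{e.pde}
\partial_tu=\m(\nabla u)\bigl(\nabla\cdot D\sigma(\nabla u)+\lambda\bigr).
\end{equation}
The dynamics enters only through the \emph{mobility} $\m$, for which linear response theory suggests a Green--Kubo formula. The assertion that the same coefficient multiplies the curvature and the field is the \emph{Einstein relation}.

Funaki and Spohn~\cite{FS} derived~\eqref{e.pde} for the Langevin dynamics, and Armstrong and Dario~\cite{AD} obtained a rate of convergence. In that model the drift is a discrete divergence. This property, called the \emph{gradient condition}, makes the dynamical term of the Green--Kubo formula vanish, and the mobility is identically one. The gradient condition is exceptional. We will see that it fails for the heat-bath dynamics as soon as $V$ is not quadratic. The macroscopic velocity is then produced by a deviation from local equilibrium of order $1/N$, where $N$ is the size of the system, and this deviation has to be identified.

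In this paper we prove~\eqref{e.pde} and the Green--Kubo formula without the gradient condition, in every dimension $d\geq2$ and for all times. We need neither monotonicity of the dynamics nor a small parameter.

\subsection{The main results}

We write $\phi^{x,z}$ for the configuration obtained by adding $z\in\R$ to $\phi(x)$, and we set
\[
D_{x,z}F(\phi):=F(\phi^{x,z})-F(\phi),\qquad \tau_x\phi:=\phi(x+\cdot),\qquad \tau_xF:=F\circ\tau_x.
\]
A function is \emph{local} if it depends only on finitely many differences $\phi(x)-\phi(y)$. We let $\B$ be the space of bounded continuous local functions and $\langle\cdot\rangle_p$ be the expectation under $\mu_p$.

In a field $h\in[-1,1]$, the jump $\phi\to\phi^{0,z}$ costs the energy $\Delta^h(\phi,z):=D_{0,z}H(\phi)-hz$. We denote its rate by $r^h(\phi,z)\,dz$. The two basic examples are the heat-bath and Metropolis rates
\[
r^h_{\mathrm{HB}}(\phi,z):=\frac{e^{-\Delta^h(\phi,z)}}{\int_\R e^{-\Delta^h(\phi,z')}\,dz'}
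\qquad\text{and}\qquad
r^h_{\mathrm{M}}(\phi,z):=k(z)\bigl(1\wedge e^{-\Delta^h(\phi,z)}\bigr),
\]
where $k$ is, for instance, a centered Gaussian or uniform density. We allow any measurable rates which satisfy the following conditions for some $K\geq1$.
\begin{itemize}
\item[(A1)] \emph{Locality.} For each $z$, the rate $r^h(\phi,z)$ is a continuous function of $h$ and of the differences $\phi(x)-\phi(0)$, $|x|_\infty\leq K$.
\item[(A2)] \emph{Detailed balance.} We have $r^h(\phi,z)=e^{-\Delta^h(\phi,z)}\,r^h(\phi^{0,z},-z)$.
\item[(A3)] \emph{Ellipticity.} We have $r^h\leq Kr^h_{\mathrm{HB}}+Ke^{-|z|/K}(1\wedge e^{-\Delta^h})$. Moreover, either $Kr^h\geq r^h_{\mathrm{HB}}$ identically, or $Kr^h\geq\indc_{\{|z|\leq1/K\}}(1\wedge e^{-\Delta^h})$ identically.
\end{itemize}
The generator and the drift are
\[
L^h:=\sum_xL^h_x,\qquad L^h_xF(\phi):=\int_\R r^h(\tau_x\phi,z)D_{x,z}F(\phi)\,dz,\qquad w^h(\phi):=\int_\R z\,r^h(\phi,z)\,dz.
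\]
We write $w^h_x:=\tau_xw^h$, and we omit the superscript when $h=0$. The mobility is defined by
\begin{equation}\label{e.mobility}
\m(p):=\inf_{G\in\B}\frac12\biggl\langle\int_\R r(\phi,z)\Bigl(z+\sum_{x\in\Z^d}D_{0,z}\tau_xG(\phi)\Bigr)^2dz\biggr\rangle_{\!p}.
\end{equation}

Fix $\lambda\in\R$. For $N\geq|\lambda|$, let $(\phi^N_t)_{t\geq0}$ be the Markov process with generator $N^2L^{\lambda/N}$ on the functions defined on $\T_N:=(\Z/N\Z)^d$. The rescaled height $u^N(t,\cdot)$ is the function on $\T^d:=(\R/\Z)^d$ which equals $N^{-1}\phi^N_t(x)$ on the cube of side $1/N$ centered at $x/N$.

\begin{theorem}[Hydrodynamic limit]\label{t.hydro}
Let $u_0\in C^2(\T^d)$. Assume that $\phi^N_0$ has a Lebesgue density $\rho^N$, and that
\begin{equation}\label{e.initial}
\sup_NN^{-d}\,\E\bigl[H(\phi^N_0)+\log_+\rho^N(\phi^N_0)\bigr]<\infty,\qquad
\lim_{N\to\infty}\E\bigl[\|u^N(0,\cdot)-u_0\|_{L^2(\T^d)}\bigr]=0.
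\end{equation}
Let $\bar u$ be the unique viscosity solution of~\eqref{e.pde} with initial datum $u_0$. Then, for every $t\geq0$,
\begin{equation}\label{e.conv}
\|u^N(t,\cdot)-\bar u(t,\cdot)\|_{L^2(\T^d)}\xrightarrow[N\to\infty]{}0\quad\text{in probability.}
\end{equation}
\end{theorem}

\begin{remark}\label{r.initial}
\begin{enumerate}
\item Assumption~\eqref{e.initial} holds for $\phi^N_0(x)=Nu_0(x/N)+U_x$, where the $U_x$ are independent and uniform on $[0,1]$. The initial state need not be a local equilibrium.
\item The proof is by compactness and, in contrast with~\cite{AD}, gives no rate of convergence.
\end{enumerate}
\end{remark}

For the heat-bath dynamics we can allow rough and deterministic initial data.

\begin{corollary}\label{c.hb}
If $r^h=r^h_{\mathrm{HB}}$, then~\eqref{e.conv} holds whenever $u_0\in C(\T^d)$ and $\|u^N(0,\cdot)-u_0\|_{L^\infty}\to0$ in probability.
\end{corollary}

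The second theorem identifies~\eqref{e.mobility} with the coefficient predicted in~\cite{Spohn}. Let $\mu_{N,p}$ be the probability measure with density proportional to $e^{-H}$ on the functions, modulo constants, such that $\phi(x)-p\cdot x$ is $N$-periodic. Here $H$ is the energy of one period. Let $\E_{N,p}$ denote the expectation for the periodic dynamics $(\phi_t)$ with generator $L$ started from $\mu_{N,p}$. Let $M_t$ be the change of volume up to time $t$, that is, the sum of all the jumps performed in one period.

\begin{theorem}[The mobility]\label{t.mobility}
The function $\m$ is continuous and bounded between two positive constants. For every $p\in\R^d$,
\begin{equation}\label{e.GK}
\m(p)=\lim_{N\to\infty}\lim_{t\to\infty}\frac{\E_{N,p}[M_t^2]}{2tN^d}
=\frac12\Bigl\langle\int_\R z^2r\,dz\Bigr\rangle_p-\lim_{N\to\infty}\int_0^\infty\sum_{x\in\T_N}\E_{N,p}\bigl[w(\phi_0)w_x(\phi_t)\bigr]\,dt.
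\end{equation}
For the heat-bath dynamics, the last limit is positive for every $p$, unless $V$ is quadratic.
\end{theorem}

Both theorems rest on a rigidity property of $\mu_p$. For a finite set $\Lambda\subseteq\Z^d$, let $E_\Lambda$ be the operator which resamples the heights in $\Lambda$ according to the Gibbs specification, and let $Q_\Lambda:=\mathrm{Id}-E_\Lambda$. We write $E_x,Q_x$ when $\Lambda=\{x\}$. We call $\xi\in L^2(\mu_p)$ a \emph{closed form} if there is a family $F_\Lambda\in L^2(\mu_p)$, indexed by the finite sets, such that
\begin{equation}\label{e.closed}
F_{\{0\}}=\xi,\qquad Q_{\Lambda'}F_\Lambda=F_{\Lambda'}\quad\text{for }\Lambda'\subseteq\Lambda,\qquad F_{x+\Lambda}=\tau_xF_\Lambda.
\end{equation}
One should think of $F_\Lambda$ as $Q_\Lambda F$ for a formal, translation-invariant, extensive quantity $F$. The volume $F=\sum_x\phi(x)$ and the sums $F=\sum_x\tau_xG$, with $G$ local, give respectively the closed forms
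\[
\omega:=\phi(0)-E_0[\phi(0)]\qquad\text{and}\qquad\dd G:=\sum_{y}\tau_{-y}Q_yG.
\]
The last sum is finite. We let $\mathcal E_p$ be the closure of $\{\dd G:G\in\B\}$ in $L^2(\mu_p)$, and we write $\partial_x:=\partial/\partial\phi(x)$.

\begin{theorem}[Classification of closed forms]\label{t.closed}
Every closed form $\xi\in L^2(\mu_p)$ satisfies $\xi-\langle\xi\,\partial_0H\rangle_p\,\omega\in\mathcal E_p$.
\end{theorem}

\subsection{Background}

\subsubsection{Interface dynamics}

The theorem of~\cite{FS} was extended to Dirichlet boundary conditions in~\cite{Nishikawa}, to some non-convex potentials in~\cite{DNV} and to some degenerate convex potentials in~\cite{Dario}. The equilibrium fluctuations were identified in~\cite{GOS}. All these works concern the Langevin dynamics. The $C^2$ regularity of $\sigma$ was proved by Armstrong and Wu~\cite{AW} when $V''$ is H\"older continuous, and by Armstrong and Dario~\cite{AD} in general. We use it in an essential way, because~\eqref{e.pde} is not in divergence form.

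Laslier and Toninelli~\cite{LT} derived an equation with a non-constant mobility for a special dynamics of lozenge tilings, which also satisfies a form of the gradient condition. For the single-flip dynamics of tilings, mixing on a nearly diffusive scale is known in several domains; see~\cite{AT} and its references. The survey~\cite{Toninelli} discusses Spohn's prediction in dimension $d\geq2$. We know of no published derivation of~\eqref{e.pde} in these dimensions in which the dynamical term of~\eqref{e.GK} is present. Funaki~\cite{FunakiGK} obtained an anisotropic curvature flow from non-gradient Glauber--Kawasaki dynamics. There the interface is the transition layer of a reaction--diffusion equation, and the local equilibria are product measures.

\subsubsection{Non-gradient systems}

The entropy method of~\cite{GPV} was extended to non-gradient conservative systems by Varadhan~\cite{Varadhan} and Quastel~\cite{Quastel}. Variational formulas such as~\eqref{e.mobility}, and the reduction of the problem to a classification of closed forms, come from these works. The classification is known for many product measures (see~\cite{BS}) and, by the work of Varadhan and Yau~\cite{VY}, for lattice gases under a strong mixing condition. A quantitative theory for exclusion processes is developed in~\cite{FGW}. These results do not apply to $\mu_p$, which is massless: already for quadratic $V$, the correlations of the gradients decay like $|x|^{-d}$ and are not absolutely summable.

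\subsection{Outline of the proof}

\subsubsection{Closed forms}

Following~\cite{Varadhan}, we approximate $\xi$ by $\dd G$, where $G$ is built from $F_\Lambda$ for a box $\Lambda$ of side $n$. With the usual choice of $G$, the boundary of the box leaves a term of order one, which one identifies using independence or mixing. We take instead $G=|\Lambda|^{-1}(F_\Lambda-SF_\Lambda)$, conditioned on the gradients in $\Lambda$. The Markov operator $S$ adds independent Gaussian variables of variance $t$ to the heights in $\Lambda$ and then resamples the interface given this noisy observation. It is the proximal sampler of~\cite{LST}, and it is closely related to stochastic localization~\cite{CE}. Given the observation, the field has a mass $t^{-1/2}$. As a result, the boundary term is of order $(t/n)^{1/2}$, while the gradient of $SF_\Lambda$ stays bounded and each of its derivatives is of order $t^{-1/2}$. For $1\ll t\ll n$, the function $SF_\Lambda$ therefore contributes only a multiple of $\omega$. This is done in Section~\ref{s.closed}, and Theorem~\ref{t.mobility} is deduced in Section~\ref{s.mobility}.

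\subsubsection{The hydrodynamic limit}

In Section~\ref{s.hydro} we use the entropy production to show that $N$ times the deviation from local equilibrium has a weak limit, in the spirit of stochastic two-scale convergence~\cite{BMW}. At almost every macroscopic point, this limit is a closed form $\xi$. The forward equation makes $\xi$ orthogonal to $\mathcal E_p$, so Theorem~\ref{t.closed} determines it up to one scalar. Testing $\xi$ against the force $\partial_0H-h$ identifies this scalar as $-\nabla\cdot D\sigma(\nabla u)-\lambda$. Testing it against the drift then gives the velocity.

This produces solutions of~\eqref{e.pde} whose second derivatives are only square integrable, and the coefficients of the equation are only known to be continuous. Appendix~\ref{s.pde} proves uniqueness in this class.

\subsection{Convention for constants}

The letters $C,c,\gamma$ stand for positive constants depending on $(d,c_-,c_+,K)$. In Section~\ref{s.hydro} and in the appendix they may also depend on $\lambda$, on the time horizon, on the initial data and on the test functions under consideration. They never depend on $N$.

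\section{Notation and preliminary results}

\subsection{Notation}

Let $\Omega$ be the space of functions $\Z^d\to\R$ modulo constants, with the product topology. We set $\Lambda_n:=[-n,n]^d\cap\Z^d$, and we let $\F_A$ be the $\sigma$-algebra generated by the differences $\phi(x)-\phi(y)$ with $x,y\in A$. For a finite set $\Lambda$, we identify $\R^\Lambda$ with the functions vanishing outside $\Lambda$ and define
\[
E^h_\Lambda F(\phi):=\frac1{Z}\int_{\R^\Lambda}F(\phi+\psi)\exp\Bigl(H(\phi)-H(\phi+\psi)+h\sum_x\psi(x)\Bigr)d\psi,\qquad Q^h_\Lambda:=\mathrm{Id}-E^h_\Lambda,
\]
where $Z$ is the normalization. The force is $j^h_x:=\partial_xH-h$, and $j^h:=j^h_0$. We use the same notation on $\T_N$, where $N$ is always taken large enough for the finite sets under consideration to embed in the torus.

By (A2), $L^h_x$ is symmetric with respect to the measure $E^h_x$, so $E^h_xL^h_x=0$ and $E^h_0w^h=0$. Integration by parts gives $E^h_0j^h=0$. By (A1), (A3) and dominated convergence, $w^h$ is local and jointly continuous in $(h,\phi)$. For $G\in\B$, the same is true of $E^h_\Lambda G$ and $L^h_xG$, which are moreover bounded uniformly in $h$.

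\subsection{Gibbs measures and the surface tension}\label{s.gibbs}

A probability measure on $\Omega$ is \emph{Gibbs} if it is invariant under every $E_\Lambda$. In that case $E_\Lambda$ is the conditional expectation given $\F_{\Lambda^c}$. The measure is \emph{tempered} if the gradients are square integrable. The surface tension is $\sigma(p):=-\lim_NN^{-d}\log(Z_{N,p}/Z_{N,0})$, where $Z_{N,p}$ is the partition function of $\mu_{N,p}$. We use the following known results.

\begin{proposition}\label{p.known}
\begin{enumerate}
\item[(i)] As $N\to\infty$, $\mu_{N,p}$ converges weakly to $\mu_p$, the unique tempered, translation-invariant, ergodic Gibbs measure with mean gradient $p$. The map $p\mapsto\mu_p$ is weakly continuous. Every tempered translation-invariant Gibbs measure is a mixture of the $\mu_p$.
\item[(ii)] We have $\langle V'(\nabla_i\phi(0))\rangle_p=D_i\sigma(p)$ and $\sum_i\langle\nabla_i\phi(0)V'(\nabla_i\phi(0))\rangle_p=p\cdot D\sigma(p)+1$.
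\item[(iii)] The function $\sigma$ belongs to $C^2(\R^d)$, and $c\,\mathrm{Id}\leq D^2\sigma\leq C\,\mathrm{Id}$.
\item[(iv)] The $\sigma$-algebra $\bigcap_n\F_{\Lambda_n^c}$ is trivial under $\mu_p$.
\end{enumerate}
\end{proposition}

Parts (i) and (ii) are proved in~\cite[Sections 2 and 3]{FS}; see also~\cite{Funaki}. The bounds in (iii) are from~\cite{FS,DGI,GOS}, and the regularity is~\cite[Theorem 1.3]{AD}. Part (iv) is the extremality of $\mu_p$, proved in~\cite[Chapter 8]{Sheffield}.

\subsection{Poincar\'e inequalities}

The first inequality below is due to Brascamp and Lieb~\cite{BL}. The second follows from the work of Ascolani, Lavenant and Zanella~\cite{ALZ}; we include a short proof.

\begin{lemma}\label{l.poincare}
Let $W\in C^2(\R^n)$ satisfy $m\,\mathrm{Id}\leq D^2W\leq M\,\mathrm{Id}$ with $m>0$, and let $\nu$ be the probability measure with density proportional to $e^{-W}$. Let $\var_i$ be the conditional variance given all coordinates but the $i$th. Then
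\[
\var_\nu F\leq\frac1m\int|\nabla F|^2\,d\nu\qquad\text{and}\qquad\var_\nu F\leq\frac Mm\sum_{i=1}^n\int\var_iF\,d\nu.
\]
\end{lemma}

\begin{proof}[Proof of the second inequality]
Let $A_i:=(-\partial_i+\partial_iW)\partial_i$ and $A:=\sum_iA_i$. For $v\in C_c^\infty(\R^n)$, integration by parts gives
\[
\sum_i\int(A_iv)^2d\nu=\sum_i\int\bigl((\partial_i^2v)^2+\partial_i^2W(\partial_iv)^2\bigr)d\nu
\leq\frac Mm\int\bigl(|D^2v|^2+\nabla v\cdot D^2W\nabla v\bigr)d\nu=\frac Mm\int(Av)^2d\nu.
\]
Since $A_iv$ has conditional mean zero in the $i$th coordinate, we deduce that
\[
\Bigl(\int FAv\,d\nu\Bigr)^2\leq\frac Mm\Bigl(\sum_i\int\var_iF\,d\nu\Bigr)\int(Av)^2d\nu.
\]
The functions $Av$ are dense among the mean-zero elements of $L^2(\nu)$ (see~\cite{CFM}), and the claim follows.
\end{proof}

Applying the lemma to the specification gives, uniformly in $h$ and $\phi$,
\begin{equation}\label{e.poincare}
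E^h_x(Q^h_xF)^2\leq CE^h_x(\partial_xF)^2\qquad\text{and}\qquad E^h_\Lambda(Q^h_\Lambda F)^2\leq C_\Lambda\sum_{x\in\Lambda}E^h_\Lambda(Q^h_xF)^2.
\end{equation}

\subsection{Estimates on the rates}

\begin{lemma}\label{l.rates}
The following estimates hold uniformly in $h$ and $\phi$.
\begin{enumerate}
\item[(i)] $\int(1+e^{\Delta^h/2})r^h\,dz\leq C$, $\ \int z^2r^h\,dz\leq C(1+|j^h|^2)$, and $E^h_0\exp(c|j^h|^2)\leq C$.
\item[(ii)] If $|j^h|\geq1/\gamma$, then $\int\indc_{\{\Delta^h\leq-\gamma|j^h|\}}r^h\,dz\geq\gamma$.
\item[(iii)] $c\,E^h_0(Q^h_0F)^2\leq\frac12E^h_0\int r^h(D_{0,z}F)^2dz\leq C\,E^h_0(Q^h_0F)^2$ whenever $E^h_0F^2<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Freeze the heights off the origin, and let $U(s)$ be the energy $H-h\phi(0)$ as a function of $s=\phi(0)$. After a translation, $\min U=U(0)=0$. Then $2dc_-\leq U''\leq2dc_+$, the force $j^h=U'(s)$ is comparable to $s$, and
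\[
\Delta^h=U(s+z)-U(s),\qquad r^h_{\mathrm{HB}}=e^{-U(s+z)}\Big/\int e^{-U},\qquad c\leq\int e^{-U}\leq C.
\]
Part (i) follows from these formulas and the upper bound in (A3). For (ii), we use the jumps landing in $[-1,1]$ in the first case of (A3), and the jumps towards $0$ of length in $[\frac1{2K},\frac1K]$ in the second. The upper bound in (iii) follows from (i) and (A2). The lower bound holds in the first case of (A3), because for the heat-bath rates the middle term equals $E^h_0(Q^h_0F)^2$.

In the second case, let $\ell:=1/(2K)$, let $\|\cdot\|$ be the norm of $L^2(e^{-U}ds)$, and set
\[
\D:=\iint_{|s-s'|\leq2\ell}(F(s)-F(s'))^2\bigl(e^{-U(s)}\wedge e^{-U(s')}\bigr)\,ds\,ds'.
\]
We may assume that $\int_{-\ell}^\ell F=0$, so that $\|F\indc_{\{|s|\leq\ell\}}\|^2\leq C\D$. For $|s|>\ell$, let $\tilde F(s)$ be the average of $F(s')$ over $s'=s-z\operatorname{sgn}s$, $z\in[\ell/2,\ell]$. For such $s'$ we have $e^{-U(s)}\leq\theta^2e^{-U(s')}$, with $\theta^2:=e^{-dc_-\ell^2/4}<1$. Hence
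\[
\|(F-\tilde F)\indc_{\{|s|>\ell\}}\|^2\leq C\D\qquad\text{and}\qquad\|\tilde F\indc_{\{|s|>\ell\}}\|\leq\theta\|F\|.
\]
It follows that $(1-\theta)\|F\|\leq C\D^{1/2}$, which gives the lower bound.
\end{proof}

\section{Closed forms for gradient Gibbs measures}\label{s.closed}

We prove Theorem~\ref{t.closed} in Section~\ref{s.proofclosed}, after two lemmas. The first concerns the smoothing operator and the second the conditional expectation onto a box. In this section $p$ is fixed, $h=0$, and $\|\cdot\|$ is the norm of $L^2(\mu_p)$.

\subsection{Smoothing by a noisy observation}

\begin{lemma}\label{l.smoothing}
Let $\Lambda$ be finite and $t\geq1$. There is a linear contraction $S$ of $L^2(\mu_p)$ such that, for every $F\in L^2(\mu_p)$, the function $SF$ is weakly differentiable in the heights in $\Lambda$ and
\begin{equation}\label{e.smoothing}
\frac1t\|F-SF\|^2+\sum_{y\in\Lambda}\|\partial_ySF\|^2+t\sum_{y\in\Lambda}\max_{x\in\Lambda}\|Q_x\partial_ySF\|^2\leq C\sum_{x\in\Lambda}\|Q_xF\|^2.
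\end{equation}
The constant does not depend on $\Lambda$ or $t$.
\end{lemma}

\begin{proof}
Let $\phi$ have law $\mu_p$, let $g$ be an independent standard Gaussian vector in $\R^\Lambda$, and set $Y:=\phi+\sqrt t\,g$. Define
\[
\bar F(Y):=\E[F(\phi)\mid Y]\qquad\text{and}\qquad SF(\phi):=\E[\bar F(Y)\mid\phi].
\]
By density, it is enough to prove~\eqref{e.smoothing} for bounded $F$. Denote by $\mathcal Q$ the sum on its right side.

Given $Y$, the vector $\psi:=\phi-Y\in\R^\Lambda$ has density proportional to $\exp(-H(Y+\psi)-|\psi|^2/2t)$. The Hessian of this potential lies between $t^{-1}$ and $t^{-1}+4dc_+$. The function $E_xF(\phi)$ depends only on $Y$ and $(\psi(y))_{y\neq x}$, so the conditional variance of $F(\phi)$ given these variables has expectation at most $\|Q_xF\|^2$. The second inequality of Lemma~\ref{l.poincare} therefore yields
\begin{equation}\label{e.condvar}
\E[\var(F(\phi)\mid Y)]\leq(1+4dc_+t)\mathcal Q.
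\end{equation}
Since $F-SF=\E[F(\phi)-\bar F(Y)\mid\phi]$, this bounds the first term of~\eqref{e.smoothing}.

Writing $\bar F$ as an integral over the values of $Y+\psi$ and differentiating gives $\partial_y\bar F(Y)=t^{-1}\cov(F(\phi),\psi(y)\mid Y)$ for $y\in\Lambda$. By the first inequality of Lemma~\ref{l.poincare}, the conditional covariance matrix of $\psi$ is at most $t\,\mathrm{Id}$. By duality and~\eqref{e.condvar},
\[
\sum_{y\in\Lambda}\E[\partial_y\bar F(Y)^2]\leq t^{-1}\E[\var(F(\phi)\mid Y)]\leq C\mathcal Q.
\]
Finally, for $x,y\in\Lambda$, differentiation and Gaussian integration by parts give
\[
\partial_ySF(\phi)=\E[\partial_y\bar F(Y)\mid\phi],\qquad\partial_x\partial_ySF(\phi)=t^{-1/2}\,\E[g(x)\,\partial_y\bar F(Y)\mid\phi].
\]
Thus $\|\partial_ySF\|^2$ and $t\|\partial_x\partial_ySF\|^2$ are both at most $\E[\partial_y\bar F(Y)^2]$. We conclude with~\eqref{e.poincare}.
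\end{proof}

\subsection{Localization}

Let $\Pi_n$ be the conditional expectation given $\F_{\Lambda_n}$ under $\mu_p$.

\begin{lemma}\label{l.local}
For $y\in\Lambda_{n-1}$, the operators $Q_y$ and $\Pi_n$ commute. For every $F\in L^2(\mu_p)$,
\begin{equation}\label{e.local}
\sum_{y\in\Lambda_n}\|Q_y\Pi_nF\|^2\leq C\sum_{y\in\Lambda_n}\|Q_yF\|^2+C\|F\|^2.
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\Lambda_{n-1}$, the orthogonal projection $E_y$ preserves the range of $\Pi_n$. This proves the first claim. We prove~\eqref{e.local} in two steps.

\smallskip
\emph{Step 1. Approximation of $\Pi_n$ in finite volume.} For $R>n$, let $P_R$ be the conditional expectation given $\F_{\Lambda_n}\vee\F_{\Lambda_R^c}$. We claim that $P_RF\to\Pi_nF$ in $L^2(\mu_p)$ as $R\to\infty$. By reverse martingale convergence, it suffices to show that
\begin{equation}\label{e.tail}
\bigcap_R\bigl(\F_{\Lambda_n}\vee\F_{\Lambda_R^c}\bigr)=\F_{\Lambda_n}\quad\text{up to null sets.}
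\end{equation}
Consider the pair formed by the differences within $\Lambda_n$ and the differences within $\Lambda_n^c$. Under the product of their laws, \eqref{e.tail} follows from Proposition~\ref{p.known}(iv), by reverse martingale convergence for product functions. Given the second component, the first has a positive Lebesgue density. The joint law is thus absolutely continuous with respect to the product law, and~\eqref{e.tail} holds under $\mu_p$.

\smallskip
\emph{Step 2. The estimate for $P_R$.} It remains to prove~\eqref{e.local} with $P_R$ in place of $\Pi_n$, for bounded $F$. By the Gibbs property, $P_R$ averages over $\phi+\mathcal V$ with weight $e^{-H}$, where $\mathcal V$ is the space of functions which vanish outside $\Lambda_R$ and are constant on $\Lambda_n$. We denote the corresponding variance and covariance by $\var_R$ and $\cov_R$.

For $b\in\R^{\Lambda_n}$, the function $s\mapsto-\log\int_{\mathcal V}e^{H(\phi)-H(\phi+sb+\psi)}d\psi$ is convex by Pr\'ekopa's theorem (see~\cite{BL}). The nonnegativity of its second derivative at $0$ reads
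\[
\var_R\Bigl(\sum_yb(y)\partial_yH\Bigr)\leq P_R\bigl[b\cdot D^2H\,b\bigr]\leq4dc_+|b|^2.
\]
By duality, every bounded function $G$ satisfies
\begin{equation}\label{e.bessel}
\sum_{y\in\Lambda_n}\cov_R(G,\partial_yH)^2\leq4dc_+\var_RG.
\end{equation}
Since $E_yF$ does not depend on $\phi(y)$, we have $\partial_yP_RE_yF=-\cov_R(E_yF,\partial_yH)$. We write $F=Q_yF+E_yF$, apply~\eqref{e.poincare} to $P_RE_yF$, and then apply~\eqref{e.bessel} to $Q_yF$. This gives
\[
\|Q_yP_RF\|\leq\|Q_yF\|+C\|\cov_R(E_yF,\partial_yH)\|\leq C\|Q_yF\|+C\|\cov_R(F,\partial_yH)\|.
\]
Squaring, summing over $y$ and applying~\eqref{e.bessel} to $F$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t.closed}}\label{s.proofclosed}

\begin{proof}
Let $(F_\Lambda)$ satisfy~\eqref{e.closed}, with $\|\xi\|\leq1$. For $\beta\in L^2(\mu_p)$, let $J\beta$ be the antiderivative of $\beta$ in the variable $\phi(0)$ such that $E_0J\beta=0$. By~\eqref{e.poincare}, $J$ is a bounded operator on $L^2(\mu_p)$. It satisfies $J\partial_0F=Q_0F$ and $J1=\omega$.

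\smallskip
\emph{Step 1. Construction of the approximation.} Let $\Lambda:=\Lambda_n$, $\Lambda':=\Lambda_{n-\sqrt n}$ and $t:=\sqrt n$. Let $S$ be given by Lemma~\ref{l.smoothing}, and set
\[
U:=F_\Lambda-SF_\Lambda,\qquad G_n:=|\Lambda|^{-1}\Pi_nU,\qquad\text{so that}\qquad\dd G_n=\frac1{|\Lambda|}\sum_{y\in\Lambda}\tau_{-y}Q_y\Pi_nU.
\]
The function $G_n$ is a limit in $L^2$ of $\F_\Lambda$-measurable elements of $\B$, so $\dd G_n\in\mathcal E_p$. Since $Q_yF_\Lambda=\tau_y\xi$ for $y\in\Lambda$, \eqref{e.smoothing} and~\eqref{e.poincare} give
\[
\|U\|^2\leq Ct|\Lambda|\qquad\text{and}\qquad\sum_{y\in\Lambda}\|Q_yU\|^2\leq C|\Lambda|.
\]

\emph{Step 2. The boundary terms vanish.} By~\eqref{e.local} and the Cauchy--Schwarz inequality, the contribution of the sites $y\in\Lambda\setminus\Lambda_{n-1}$ to $\dd G_n$ has norm at most
\[
C|\Lambda|^{-1}\bigl(n^{d-1}\,t|\Lambda|\bigr)^{1/2}\leq Cn^{-1/4}.
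\]
At the other sites, $Q_y\Pi_nU=\Pi_nQ_yU$. Hence the contribution of $\Lambda_{n-1}\setminus\Lambda'$ has norm at most $C(|\Lambda\setminus\Lambda'|/|\Lambda|)^{1/2}\leq Cn^{-1/4}$, and that of $\Lambda'$ has norm at most $C$. In particular $(\dd G_n)$ is bounded in $L^2(\mu_p)$.

Fix $G\in\B$. For large $n$, the function $\tau_yG$ is $\F_\Lambda$-measurable for all $y\in\Lambda'$, so $\Pi_n$ can be dropped when we test against it. We obtain
\begin{equation}\label{e.weak}
\langle G\,\dd G_n\rangle_p=\langle G\,(\xi-J\beta_n)\rangle_p+o(1),\qquad\text{where}\quad\beta_n:=\frac1{|\Lambda|}\sum_{y\in\Lambda'}\tau_{-y}\partial_ySF_\Lambda.
\end{equation}

\emph{Step 3. The smoothed part is a multiple of $\omega$.} By~\eqref{e.smoothing}, $\|\beta_n\|\leq C$, and $\|Q_x\beta_n\|\leq Ct^{-1/2}$ for $|x|_\infty\leq\sqrt n$. Along a subsequence, $\beta_n$ converges weakly to a function $\beta$ with $Q_x\beta=0$ for every $x$. By~\eqref{e.poincare}, $\beta=E_{\Lambda_R}\beta$ for every $R$, so $\beta$ is constant by Proposition~\ref{p.known}(iv). By~\eqref{e.weak}, $\dd G_n$ converges weakly to $\xi-\beta\omega$ along the subsequence. Closed subspaces are weakly closed, so $\xi-\beta\omega\in\mathcal E_p$.

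\smallskip
\emph{Step 4. The value of $\beta$.} Let $G\in\B$ be $\F_A$-measurable, with $A$ finite. Integrating by parts in the directions $\indc_{\{0\}}$ and $\indc_A$, and using that $G$ is constant in the second direction, we find
\begin{equation}\label{e.periods}
\langle\omega\,\partial_0H\rangle_p=1\qquad\text{and}\qquad\langle\dd G\,\partial_0H\rangle_p=\Bigl\langle G\sum_{y\in A}\partial_yH\Bigr\rangle_p=0.
\end{equation}
Therefore $\beta=\langle\xi\,\partial_0H\rangle_p$.
\end{proof}

\section{The mobility and the Green--Kubo formula}\label{s.mobility}

We first restate Theorem~\ref{t.closed} in terms of the dynamics, and then prove Theorem~\ref{t.mobility}. Define
\[
\D_p(\xi,\zeta):=\frac12\Bigl\langle\int_\R r\,D_{0,z}\xi\,D_{0,z}\zeta\,dz\Bigr\rangle_p=-\langle\xi L_0\zeta\rangle_p.
\]
By Lemma~\ref{l.rates}(iii), $\D_p$ is a scalar product on the range of $Q_0$, equivalent to that of $L^2(\mu_p)$. Let $\omega_p$ be the component of $\omega$ which is $\D_p$-orthogonal to $\mathcal E_p$. Since $D_{0,z}\omega=z$, the definition~\eqref{e.mobility} means that $\m(p)=\D_p(\omega_p,\omega_p)$.

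\begin{corollary}\label{c.harmonic}
Let $\xi\in L^2(\mu_p)$ be a closed form and $\alpha:=\langle\xi\,\partial_0H\rangle_p$. Then $\D_p(\xi,\xi)\geq\alpha^2\m(p)$. If $\xi$ is $\D_p$-orthogonal to $\mathcal E_p$, then $\langle\xi w\rangle_p=-\alpha\,\m(p)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{t.closed}, $\xi\in\alpha\omega_p+\mathcal E_p$, which gives the inequality. In the orthogonal case $\xi=\alpha\omega_p$. Since $w=L_0\omega$, we get $\langle\xi w\rangle_p=-\alpha\D_p(\omega_p,\omega)=-\alpha\,\m(p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.mobility}]
\emph{Step 1. Bounds.} By Lemma~\ref{l.rates}(i), $\m(p)\leq\D_p(\omega,\omega)\leq C$. By~\eqref{e.periods} and Lemma~\ref{l.rates}, $1=\langle\omega_p\,\partial_0H\rangle_p^2\leq C\m(p)$.

\smallskip
\emph{Step 2. The formula on the torus.} The operator $L$ has a spectral gap in $L^2(\mu_{N,p})$. This follows from Lemma~\ref{l.rates}(iii) and from Lemma~\ref{l.poincare}, applied with $\phi(0)$ fixed. Let $W:=\sum_{x\in\T_N}w_x$, and let $\Gamma_N$ be the mean-zero solution of $-L\Gamma_N=W$. It is translation invariant and minimizes
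\[
\Gamma\mapsto\frac1{2N^d}\sum_{x\in\T_N}\mu_{N,p}\Bigl[\int r(\tau_x\phi,z)(z+D_{x,z}\Gamma)^2dz\Bigr]
=\frac12\mu_{N,p}\Bigl[\int z^2r\,dz\Bigr]-N^{-d}\mu_{N,p}\bigl[2W\Gamma+\Gamma L\Gamma\bigr].
\]
Since $\Gamma_N=\int_0^\infty e^{tL}W\,dt$, the minimum is
\[
\m_N(p)=\frac12\mu_{N,p}\Bigl[\int z^2r\,dz\Bigr]-\int_0^\infty\sum_{x\in\T_N}\E_{N,p}\bigl[w(\phi_0)w_x(\phi_t)\bigr]\,dt.
\]
The process $M_t+\Gamma_N(\phi_t)-\Gamma_N(\phi_0)$ is a martingale with second moment $2tN^d\m_N(p)$. Hence the inner limit in~\eqref{e.GK} equals $\m_N(p)$. The first term of $\m_N(p)$ converges because $E_0\int z^2r\,dz\in\B$. To prove~\eqref{e.GK}, it remains to show that $\m_N(p)\to\m(p)$.

\smallskip
\emph{Step 3. Convergence and continuity.} We treat both questions at once. Let $(\nu_n,m_n)$ be either $(\mu_{n,p},\m_n(p))$, or $(\mu_{p_n},\m(p_n))$ with $p_n\to p$. In both cases $\nu_n\to\mu_p$ weakly. For $G\in\B$, the function $E_0\int r\,(z+\sum_xD_{0,z}\tau_xG)^2dz$ belongs to $\B$. Using $\sum_x\tau_xG$ as a competitor gives $\limsup m_n\leq\m(p)$.

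For the converse, let $\Gamma_n$ be the minimizer of Step~2 in the first case. In the second case, let it be the formal sum $\sum_x\tau_xG_n$, where $G_n$ attains the infimum defining $\m(p_n)$ within $1/n$. Set
\[
F^n_\Lambda:=Q_\Lambda\Bigl(\sum_{x\in\Lambda}\phi(x)+\Gamma_n\Bigr),\qquad\xi_n:=F^n_{\{0\}}.
\]
For fixed sets and large $n$, these functions satisfy~\eqref{e.closed}. We have $-\nu_n[\xi_nL_0\xi_n]\leq m_n+1/n$, so $\nu_n[(F^n_\Lambda)^2]\leq C_\Lambda$ by Lemma~\ref{l.rates}(iii) and~\eqref{e.poincare}. Moreover $\nu_n[\xi_n\partial_0H]=1$. This is~\eqref{e.periods} in the second case; in the first it follows from translation invariance and $\sum_{x\in\T_n}\partial_xH=0$.

Pass to a subsequence along which $m_n$ tends to its lower limit. We have $\limsup|\nu_n[F^n_\Lambda G]|\leq C_\Lambda\langle G^2\rangle_p^{1/2}$ for $G\in\B$. A diagonal argument thus gives a further subsequence and functions $F_\Lambda\in L^2(\mu_p)$ such that $\nu_n[F^n_\Lambda G]\to\langle F_\Lambda G\rangle_p$ for all $G\in\B$. Since $Q_\Lambda$ and $\tau_x$ preserve $\B$, the relations~\eqref{e.closed} pass to the limit, and $\xi:=F_{\{0\}}$ is a closed form. By Lemma~\ref{l.rates}(i), $\partial_0H$ has Gaussian tails under $\nu_n$, uniformly in $n$. Truncating it, we find that $\langle\xi\,\partial_0H\rangle_p=1$. Finally, for $G\in\B$,
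\[
m_n+1/n\geq-2\nu_n[\xi_nL_0G]+\nu_n[GL_0G]\longrightarrow2\D_p(\xi,G)-\D_p(G,G).
\]
Letting $G\to\xi$ in $L^2(\mu_p)$ and applying Corollary~\ref{c.harmonic}, we obtain $\liminf m_n\geq\D_p(\xi,\xi)\geq\m(p)$.

\smallskip
\emph{Step 4. The heat-bath dynamics.} Suppose that the last limit in~\eqref{e.GK} vanishes, that is, $\m(p)=\D_p(\omega,\omega)$. Then $\langle w\,\dd G\rangle_p=0$ for all $G\in\B$, so $W:=\sum_{x\in\Lambda_4}w_x$ satisfies $\Pi_4W=0$. The function $Q_{e_1}W$ is continuous and $\F_{\Lambda_4}$-measurable. By Lemma~\ref{l.local} it vanishes, so $W$ does not depend on $\phi(e_1)$.

We have $w_x=\kappa\bigl((\phi(y))_{y\sim x}\bigr)-\phi(x)$, where $\kappa(s_1,\dots,s_{2d})$ is the mean of the density proportional to $\prod_ie^{-V(s-s_i)}$. The function $\kappa$ is symmetric and $C^2$, with $\kappa(0)=0$ and $\sum_i\partial_i\kappa=1$. Among the $w_x$, only $w_0$ involves both $\phi(e_1)$ and $\phi(-e_1)$. Hence $\partial_i\partial_k\kappa=0$ for $i\neq k$, and then also for $i=k$. So $\kappa$ is the arithmetic mean.

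This property characterizes the Gaussian law~\cite{KLR}. Indeed, it says that for independent $X_1,\dots,X_{2d}$ with density proportional to $e^{-V}$, the sum has conditional mean zero given the differences. The function $\Lambda(s):=\log\E[e^{sX_1}]$ then satisfies $\sum_i\Lambda'(s_i)=0$ whenever $\sum_is_i=0$. Since $2d\geq3$, $\Lambda'$ is additive, hence linear, and $V$ is quadratic.
\end{proof}

\begin{remark}
For the heat-bath dynamics, Step~1 and the Brascamp--Lieb inequality give
\[
\langle\partial_0^2H\rangle_p^{-1}\leq\m(p)\leq\langle(\partial_0^2H)^{-1}\rangle_p.
\]
Suppose that $V''<c_+$ and $V''(s)\to c_+$ as $|s|\to\infty$. Then $\m>(2dc_+)^{-1}$ everywhere. Since the variance of $\nabla\phi(0)$ under $\mu_p$ is bounded uniformly in $p$, $\m(p)$ tends to this value as $\min_i|p_i|\to\infty$. So the mobility is not constant in general.
\end{remark}

\section{The hydrodynamic limit}\label{s.hydro}

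This section proves Theorem~\ref{t.hydro}. Section~\ref{s.apriori} contains the a priori estimates. Sections~\ref{s.leq} and~\ref{s.corr} identify the local equilibrium and its first-order correction, and Section~\ref{s.end} concludes.

We fix $T>0$, set $h:=\lambda/N$, and write $\Av_x:=N^{-d}\sum_{x\in\T_N}$. Inside an expectation $\E$, functions of the configuration are evaluated at $\phi^N_t$.

\subsection{Entropy production and a priori estimates}\label{s.apriori}

The dynamics is reversible with respect to the infinite measure $\pi(d\phi):=\exp(-H+h\sum_x\phi(x))\,d\phi$. Let $f_t$ be the density of the law of $\phi^N_t$ with respect to $\pi$. The normalized energy and entropy production are
\[
e(t):=1+N^{-d}\,\E[H],\qquad I(t):=\frac{N^2}2\Av_x\iint r^h(\tau_x\phi,z)\,D_{x,z}f_t\,D_{x,z}\log f_t\,dz\,d\pi.
\]
The entropy production controls the expectation of functions with conditional mean zero.

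\begin{lemma}\label{l.current}
Let $\Lambda$ be finite, let $(G_x)_{x\in\T_N}$ satisfy $E^h_{x+\Lambda}G_x=0$, and set $\Sigma:=\Av_x\E[E^h_{x+\Lambda}G_x^2]$. At every time,
\begin{align}
N\bigl|\Av_x\E[G_x]\bigr|&\leq C_\Lambda I^{1/2}\bigl(\Sigma+\Av_x\E[G_x^2]\bigr)^{1/2},\label{e.current1}\\
N\bigl|\Av_x\E[G_x]\bigr|&\leq C_\Lambda I^{1/2}\Sigma^{1/2}+C_\Lambda N^{-1}I\max_x\|G_x\|_\infty.\label{e.current2}
\end{align}
\end{lemma}

\begin{proof}
Let $g:=\sqrt{f_t}$, $g_x:=E^h_{x+\Lambda}g$ and $q_x:=g-g_x$. The inequality $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^2$, Lemma~\ref{l.rates}(iii) and~\eqref{e.poincare} give $\Av_x\int q_x^2\,d\pi\leq C_\Lambda N^{-2}I$. Since $\int G_xg_x^2\,d\pi=0$,
\[
\E[G_x]=\int G_xq_x(g+g_x)\,d\pi=\int G_x(2q_xg_x+q_x^2)\,d\pi.
\]
By Jensen's inequality, $\int G_x^2g_x^2\,d\pi\leq\E[E^h_{x+\Lambda}G_x^2]$. Both bounds follow from the Cauchy--Schwarz inequality.
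\end{proof}

Let $(\chi_l)_{l\geq0}$ be the real trigonometric orthonormal basis of $L^2(\T^d)$, with $\chi_0=1$, and let $\hat u_l:=\int u\chi_l$. A function $\Phi$ on $L^2(\T^d)$ is \emph{cylindrical} if $\Phi(u)=\varphi(\hat u_0,\dots,\hat u_k)$, where $\varphi$ is smooth and its derivatives of each positive order are bounded. We set $\Phi'(u;y):=\sum_l\partial_l\varphi(\hat u_0,\dots,\hat u_k)\chi_l(y)$. A jump of size $z$ at $x$ changes $\hat u^N_l$ by $zN^{-d-1}(\chi_l(x/N)+O(N^{-2}))$. Taylor's formula and Lemma~\ref{l.rates}(i) therefore give
\begin{equation}\label{e.LPhi}
N^2L^h\Phi(u^N)=N\Av_x\bigl[\Phi'(u^N;x/N)\,w^h_x\bigr]+O\bigl(N^{-1}(1+N^{-d}H)\bigr).
\end{equation}
By uniform convexity, resampling the heights in $x+\Lambda$ moves them on average by at most $C_\Lambda(1+\sum_{y\in x+\Lambda}|j^h_y|)$. Hence
\begin{equation}\label{e.freeze}
\bigl|\Phi(u^N)-E^h_{x+\Lambda}\Phi(u^N)\bigr|\leq C_\Lambda N^{-d-1}\Bigl(1+\sum_{y\in x+\Lambda}|j^h_y|\Bigr).
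\end{equation}
To apply Lemma~\ref{l.current} to an expression with a cylindrical factor, we replace this factor by its image under $E^h_{x+\Lambda}$. We call this \emph{freezing}. By~\eqref{e.freeze}, the error is negligible even after multiplication by $N$.

\begin{lemma}\label{l.apriori}
For every cylindrical function $\Phi$,
\[
\sup_{t\leq T}\bigl(e(t)+\E|\hat u^N_0(t)|\bigr)+\int_0^TI(t)\,dt\leq C\qquad\text{and}\qquad\Bigl|\frac d{dt}\E[\Phi(u^N)]\Bigr|\leq C\bigl(1+I(t)^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
Write $a:=\hat u^N_0$ and $A(t):=\E[\sqrt{1+a^2}]$. By Lemma~\ref{l.rates}(i), $L^h(H+|a|)$ is at most an $N$-dependent multiple of $1+H$. So $e$ and $A$ are locally bounded for fixed $N$. The operator $L^h$ is symmetric and bounded on $L^1(\pi)$, and the usual entropy computation gives
\[
\int f_t\log f_t\,d\pi+N^d\int_0^tI\leq\int f_0\log f_0\,d\pi\leq CN^d.
\]
(One truncates the logarithm, differentiates in time and removes the truncation by Fatou's lemma. The negative part of $f_t\log f_t$ is integrable because $e(t)$ and $A(t)$ are finite.)

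The Lebesgue density $\rho_t$ of $\phi^N_t$ satisfies $\log f_t=\log\rho_t+H-\lambda N^da$. Integrating along a spanning tree shows that $\int e^{-H/2-|a|}d\phi\leq C^{N^d}$. By Jensen's inequality, $\E[\log\rho_t]\geq-\frac12\E[H]-A(t)-CN^d$. Consequently,
\begin{equation}\label{e.eA}
e(t)+\int_0^tI\leq CA(t).
\end{equation}
On the other hand, \eqref{e.LPhi}, freezing and~\eqref{e.current1} give
\[
\Bigl|\frac d{dt}\E[\Phi(u^N)]\Bigr|\leq C\bigl(I(t)e(t)\bigr)^{1/2}+CN^{-1}e(t).
\]
For $\Phi=\sqrt{1+a^2}$, this yields $A(t)\leq C+\int_0^t(\delta I+C\delta^{-1}e)$ for every $\delta\in(0,1)$. We insert this in~\eqref{e.eA} with $\delta$ small and apply Gr\"onwall's lemma.
\end{proof}

Let $\bP_N$ be the law of $(t,x/N,u^N(t,\cdot),\tau_x\phi^N_t)$, where $t$ is uniform on $[0,T]$ and $x$ is uniform on $\T_N$. This is a probability measure on $[0,T]\times\T^d\times L^2(\T^d)\times\Omega$. We denote a generic point of this space by $(t,y,u,\phi)$, and the expectation by $\bE_N$. The next estimate will show that very large forces do not affect the velocity.

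\begin{lemma}\label{l.tail}
For every $M\geq C$, we have $\bP_N[|j^h|\geq M]\leq Ce^{-cM}+CN^{-2}M^{-1}$.
\end{lemma}

\begin{proof}
Let $a:=\bE_N\int\indc_{\{\Delta^h\leq-\gamma M\}}r^h\,dz$ and $b:=\bE_N\int\indc_{\{\Delta^h\geq\gamma M\}}r^h\,dz$. By Lemma~\ref{l.rates}, $a\geq\gamma\bP_N[|j^h|\geq M]$ and $b\leq Ce^{-\gamma M/2}$. By (A2), $a$ and $b$ are the integrals of $f_t(\phi)$ and $f_t(\phi^{x,z})$ over the same set of jumps, against the measure $T^{-1}dt\,\Av_xr^h(\tau_x\phi,z)\,dz\,d\pi$. The function $(a,b)\mapsto(a-b)\log(a/b)$ is nonnegative, convex and homogeneous. Jensen's inequality and Lemma~\ref{l.apriori} thus give $(a-b)\log(a/b)\leq CN^{-2}$. Hence either $a\leq e^{\gamma M/4}b$ or $a\leq CN^{-2}M^{-1}$.
\end{proof}

\subsection{Local equilibrium}\label{s.leq}

By Lemma~\ref{l.apriori} and the discrete Rellich theorem, the laws of $u^N(t,\cdot)$ on $L^2(\T^d)$ are tight, uniformly in $t\leq T$. The functions $t\mapsto\E[\Phi(u^N)]$ are equicontinuous. We may therefore pass to a subsequence along which the law of $u^N(t,\cdot)$ converges for every $t$ to a measure $\nu_t$, and $\bP_N$ converges weakly to a measure $\bP$. The map $t\mapsto\nu_t$ is weakly continuous, $\nu_0=\delta_{u_0}$, and the law of $(t,y,u)$ under $\bP$ is $T^{-1}dt\,dy\,\nu_t(du)$. Since $\bE_N|\nabla\phi(0)|^2\leq C$, the convergence extends to test functions of linear growth in the gradients, and $\bE|\nabla\phi(0)|^2\leq C$.

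Let $\M$ be the span of the functions $g(t,y)\Phi(u)$, with $g$ smooth and $\Phi$ bounded and cylindrical. The span $\M\otimes\B$ of the products $\Theta(t,y,u)G(\phi)$ is dense in $L^2(\bP)$. On functions of $(t,y,u,\phi)$, the operators $E_\Lambda$, $Q_\Lambda$ and $\tau_x$ act on $\phi$ alone. We write $\Psi_N\to\Psi$ if $\Psi_N=\sum_{l\leq k}\Theta_lG_{l,N}$ and $\Psi=\sum_{l\leq k}\Theta_lG_l$, where $\Theta_l\in\M$, and the $G_{l,N}\in\B$ depend on a fixed finite set and converge to $G_l$ boundedly and locally uniformly. In this case, freezing and~\eqref{e.current2} give
\begin{equation}\label{e.key}
\limsup_{N\to\infty}N\bigl|\bE_N[Q^h_\Lambda\Psi_N]\bigr|\leq C_\Lambda\,\bE\bigl[E_\Lambda(Q_\Lambda\Psi)^2\bigr]^{1/2},
\end{equation}
with a constant independent of $\Psi$. We also have the exact identity
\begin{equation}\label{e.shift}
\bE_N[\Theta(t,y,u)\,\tau_xG]=\bE_N[\Theta(t,y-x/N,u)\,G].
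\end{equation}

\begin{proposition}\label{p.leq}
Under $\bP$, almost surely $u\in H^1(\T^d)$, and the conditional law of $\phi$ given $(t,y,u)$ is $\mu_{\nabla u(y)}$.
\end{proposition}

The proof combines the use of Proposition~\ref{p.known}(ii) made in~\cite{FS} with a truncation in the style of~\cite{BM}.

\begin{proof}
\emph{Step 1. The conditional law is a mixture.} By~\eqref{e.key}, $\bE[Q_\Lambda\Psi]=0$ for all $\Psi\in\M\otimes\B$. Together with~\eqref{e.shift}, this shows that the conditional law of $\phi$ is almost surely a tempered translation-invariant Gibbs measure. Let $p=p(\phi)$ be the spatial average of $\nabla\phi$. By Proposition~\ref{p.known}(i), the law of $\phi$ given $(t,y,u,p)$ is $\mu_p$. Summing by parts in $\bE_N[\Theta\,\nabla_i\phi(0)]$ and passing to the limit gives $\bE[\Theta\,p_i]=-\bE[\int u\,\partial_{y_i}\Theta\,dy]$ for $\Theta\in\M$. Hence $u\in H^1(\T^d)$ almost surely, and
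\begin{equation}\label{e.meanp}
\nabla u(y)=\bE[p\mid t,y,u]\in L^2(\bP).
\end{equation}

\emph{Step 2. A microscopic energy inequality.} For $\delta>0$, let $b_\delta$ be a smooth odd function with $0\leq b_\delta'\leq1$, $|b_\delta|\leq2\delta$ and $b_\delta'$ compactly supported, such that $b_\delta(s)=s$ for $|s|\leq\delta$. For $k\geq1$, set
\[
v_k(u;y):=\sum_{l\leq k}b_k(\hat u_l)\chi_l(y),\qquad X(x):=N\,b_\delta\bigl(u^N(x/N)-v_k(u^N;x/N)\bigr).
\]
The functions $G_x:=X(x)j^h_x-\partial_xX(x)$ satisfy $E^h_xG_x=0$. Moreover $|X|\leq2\delta N$ and $|\partial_xX(x)|\leq1+C_kN^{-d}$. We apply~\eqref{e.current1}, use $|hX|\leq C\delta$ and sum by parts. The result is
\begin{equation}\label{e.divcurl}
\limsup_{N\to\infty}\frac1T\int_0^T\Av_x\sum_i\E\bigl[\nabla_iX(x)\,V'(\nabla_i\phi(x))\bigr]\,dt\leq1+C\delta,
\end{equation}
where $C$ does not depend on $k$ or $\delta$.

\smallskip
\emph{Step 3. The mixture is trivial.} Write $s:=\nabla_i\phi(x)$ and $q:=\partial_{y_i}v_k(u^N;x/N)$. Then $\nabla_iX(x)=\vartheta\,(s-q+O_k(N^{-1}))$ for some $\vartheta\in[0,1]$. We can take $\vartheta=1$ unless $|u^N-v_k|>\delta$ at one end of the edge. Since $sV'(s)\geq0$, we have, for every $A\geq1$,
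\[
\vartheta(s-q)V'(s)\geq\bigl(sV'(s)\bigr)\wedge A-qV'(s)-\indc_{\{\vartheta\neq1\}}\bigl(A+|qV'(s)|\bigr).
\]
By the Cauchy--Schwarz and Chebyshev inequalities, the upper limit as $N\to\infty$ of the average of the last term is at most
\[
CA\,\bE\bigl[1\wedge\delta^{-2}\|u-v_k(u;\cdot)\|_{L^2}^2\bigr]^{1/2}+C\,\bE\bigl[(|\nabla v_k|-A)_+^2\bigr]^{1/2}.
\]
As $k\to\infty$, $v_k(u;\cdot)\to u$ in $L^2(\T^d)$, and $\nabla v_k\to\nabla u$ in $L^2(\bP)$ by Parseval's identity and dominated convergence. We let successively $k\to\infty$, $A\to\infty$ and $\delta\to0$ in~\eqref{e.divcurl}, and obtain
\[
\sum_i\bE\bigl[(\nabla_i\phi(0)-\partial_iu(y))\,V'(\nabla_i\phi(0))\bigr]\leq1.
\]
By Proposition~\ref{p.known}(ii), this means that $\bE[(p-\nabla u)\cdot D\sigma(p)]\leq0$. By~\eqref{e.meanp}, $\bE[(p-\nabla u)\cdot D\sigma(\nabla u)]=0$. Subtracting, and using the uniform convexity of $\sigma$, gives $p=\nabla u(y)$ almost surely.
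\end{proof}

\subsection{The first-order correction to local equilibrium}\label{s.corr}

\begin{proposition}\label{p.corr}
Along a further subsequence, there exists $\xi\in L^2(\bP)$ with the following properties.
\begin{enumerate}
\item[(i)] For almost every $(t,y,u)$, and with $p=\nabla u(y)$, the function $\xi(t,y,u,\cdot)\in L^2(\mu_p)$ is a closed form which is $\D_p$-orthogonal to $\mathcal E_p$.
\item[(ii)] For every $\Theta\in\M$, we have $N\bE_N[\Theta\,w^h]\to\bE[\Theta\,\xi w]$ and $N\bE_N[\Theta\,j^h]\to\bE[\Theta\,\xi\,\partial_0H]$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Construction of the closed form.} By Proposition~\ref{p.leq}, the $Q_\Lambda$ are orthogonal projections of $L^2(\bP)$, and the right side of~\eqref{e.key} equals $C_\Lambda\|Q_\Lambda\Psi\|_{L^2(\bP)}$. A diagonal argument over a countable dense family of test functions gives a subsequence and functions $F_\Lambda\in L^2(\bP)$ such that
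\begin{equation}\label{e.twoscale}
N\bE_N[Q^h_\Lambda\Psi_N]\longrightarrow\bE[F_\Lambda\Psi]\qquad\text{whenever }\Psi_N\to\Psi.
\end{equation}
We set $\xi:=F_{\{0\}}$. For $\Lambda'\subseteq\Lambda$ we have $Q^h_\Lambda Q^h_{\Lambda'}=Q^h_{\Lambda'}$. Taking $\Psi_N=Q^h_{\Lambda'}\Psi$ thus gives $Q_{\Lambda'}F_\Lambda=F_{\Lambda'}$. By~\eqref{e.shift} and Taylor's formula,
\[
\bE[F_{x+\Lambda}\,\Theta\,\tau_xG]=\lim_NN\bE_N\bigl[\Theta(t,y-x/N,u)\,Q^h_\Lambda G\bigr]=\bE[F_\Lambda\Theta G]-\bE[(x\cdot\nabla_y\Theta)\,Q_\Lambda G].
\]
The last term vanishes, so $F_{x+\Lambda}=\tau_xF_\Lambda$. These countably many identities hold simultaneously for almost every $(t,y,u)$. Hence $\xi(t,y,u,\cdot)$ is a closed form.

\smallskip
\emph{Step 2. Orthogonality.} Let $G\in\B$ and $\Theta=g\Phi\in\M$, with $g$ vanishing at $t=0$ and $t=T$. Set $Z:=\Av_xg(t,x/N)\tau_xG$, which is bounded. Dynkin's formula gives
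\[
\int_0^T\E\bigl[\Phi(u^N)\,\partial_tZ+N^2L^h(\Phi(u^N)Z)\bigr]\,dt=0.
\]
We divide by $NT$ and expand $L^h(\Phi Z)$. The cross term is negligible, because $|D_{x,z}\Phi\,D_{x,z}Z|\leq C|z|N^{-2d-1}$. By~\eqref{e.LPhi}, we are left with
\[
N\bigl|\bE_N[\Theta\,L^hG]\bigr|\leq C\int_0^T\E\bigl|\Av_x\Phi'(u^N;x/N)\,w^h_x\bigr|\,dt+o(1).
\]
Since $\Phi'$ is smooth in $y$, we may replace $w^h_x$ by its average over $x+\Lambda_\ell$, for any fixed $\ell$. The upper limit of the right side is thus at most $C|\Lambda_\ell|^{-1}\bE|\sum_{x\in\Lambda_\ell}w_x|$. This is $O(\ell^{-d/2})$, since $E_xw_x=0$ implies that $\bE[w_xw_{x'}]=0$ for $|x-x'|_\infty>K$. Therefore $N\bE_N[\Theta\,L^hG]\to0$.

On the other hand, $L^hG$ is the finite sum $\sum_xQ^h_xL^h_xG$. By~\eqref{e.twoscale},
\[
0=\sum_x\bE[\Theta\,\tau_x\xi\,L_xG]=\bE[\Theta\,\xi\,L_0\dd G]=-\bE\bigl[\Theta\,\D_{\nabla u(y)}(\xi,\dd G)\bigr].
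\]
So $\D_{\nabla u(y)}(\xi,\dd G)=0$ almost surely. For each $n$, we let $G$ range over a countable, uniformly dense set of compactly supported continuous functions of the differences in $\Lambda_n$. The corresponding forms $\dd G$ are dense in $\mathcal E_p$ for every $p$. This proves (i).

\smallskip
\emph{Step 3. The unbounded observables.} Let $G^h$ be $w^h$ or $j^h$, so that $G^h=Q^h_0G^h$ and $|G^h|\leq C(1+|j^h|)$. Let $\zeta$ be continuous with $\indc_{[-1,1]}\leq\zeta\leq\indc_{[-2,2]}$, and set $\zeta_k:=\zeta(j^h/k)$. With $M:=\sqrt N$, we decompose
\[
G^h=Q^h_0(\zeta_kG^h)+Q^h_0\bigl((\zeta_M-\zeta_k)G^h\bigr)+Q^h_0\bigl((1-\zeta_M)G^h\bigr)
\]
and consider the three contributions to $N\bE_N[\Theta G^h]$. By~\eqref{e.twoscale}, the first converges to $\bE[\Theta\,\xi\,\zeta(\partial_0H/k)G^0]$. By freezing, \eqref{e.current2} and Lemma~\ref{l.rates}(i), the second is at most $Ce^{-ck^2}+CM/N$ in absolute value. By the Cauchy--Schwarz inequality and Lemma~\ref{l.tail}, the third is at most
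\[
CN\,\bP_N[|j^h|\geq M]^{1/2}+CNe^{-cM^2}\leq CM^{-1/2}+CNe^{-cM}.
\]
Letting $N\to\infty$ and then $k\to\infty$ proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{t.hydro}}\label{s.end}

We use the superposition principle of Ambrosio and Trevisan~\cite[Theorem 7.1]{AmT}, which reads as follows. Let $(\nu_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$, and let $\mathbf v$ be a Borel vector field whose coordinates belong to $L^1(dt\,\nu_t)$. Assume that $\frac d{dt}\int\Phi\,d\nu_t=\int\nabla\Phi\cdot\mathbf v\,d\nu_t$ in the sense of distributions, for every bounded cylindrical $\Phi$. Then there is a probability measure on continuous paths which has marginals $\nu_t$ and is concentrated on coordinatewise integral solutions of $\dot u=\mathbf v(u)$.

\begin{proof}[Proof of Theorem~\ref{t.hydro}]
\emph{Step 1. Identification of the velocity.} Let $\alpha(t,y,u):=\langle\xi\,\partial_0H\rangle_{\nabla u(y)}$, which belongs to $L^2(\bP)$. For $\Theta\in\M$, summation by parts and Propositions~\ref{p.known}(ii), \ref{p.leq} and~\ref{p.corr}(ii) give
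\[
\bE[\Theta\,\alpha]=\lim_NN\bE_N[\Theta\,j^h]=\bE\bigl[\nabla_y\Theta\cdot D\sigma(\nabla u)-\lambda\Theta\bigr].
\]
Thus, for $dt\,\nu_t$-almost every $(t,u)$, we have $\nabla\cdot D\sigma(\nabla u)+\lambda=-\alpha(t,\cdot,u)$ in the sense of distributions on $\T^d$. The method of difference quotients shows that $u\in H^2(\T^d)$, and
\begin{equation}\label{e.H2}
\int_0^T\!\!\int\|\nabla^2u\|_{L^2}^2\,\nu_t(du)\,dt<\infty.
\end{equation}
Define $\mathbf v(u):=\m(\nabla u)(\nabla\cdot D\sigma(\nabla u)+\lambda)$ for $u\in H^2(\T^d)$, and $\mathbf v:=0$ elsewhere. By Proposition~\ref{p.corr} and Corollary~\ref{c.harmonic},
\begin{equation}\label{e.velocity}
N\bE_N[\Theta\,w^h]\longrightarrow-\bE\bigl[\Theta\,\alpha\,\m(\nabla u(y))\bigr]=\bE\bigl[\Theta\,\mathbf v(u)(y)\bigr].
\end{equation}

\emph{Step 2. The conclusion.} Let $\Phi$ be bounded and cylindrical. We apply~\eqref{e.velocity} with $\Theta=g(t)\Phi'(u;y)$, $g\in C_c^\infty(0,T)$. In view of~\eqref{e.LPhi}, this gives
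\[
\frac d{dt}\int\Phi\,d\nu_t=\int\!\!\int_{\T^d}\Phi'(u;y)\,\mathbf v(u)(y)\,dy\,\nu_t(du).
\]
We identify $u$ with $(\hat u_l)_{l\geq0}$ and apply the superposition principle. By~\eqref{e.H2}, almost every path belongs to $H^1(0,T;L^2)\cap L^2(0,T;H^2)$, starts from $u_0$ and solves~\eqref{e.pde} almost everywhere. By Proposition~\ref{p.unique} below, it equals $\bar u$. Hence $\nu_t=\delta_{\bar u(t,\cdot)}$ for every $t\leq T$. The argument applies to any initial subsequence, and~\eqref{e.conv} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.hb}]
Couple two heat-bath processes by updating the same sites at the same times with the same quantile. Since $V$ is convex, the law of the new height is stochastically increasing in the neighboring heights. It also commutes with vertical shifts. The supremum distance between the two processes is therefore nonincreasing. By the comparison principle, the same holds for viscosity solutions of~\eqref{e.pde}. It now suffices to approximate $u_0$ uniformly by smooth functions, and to apply Theorem~\ref{t.hydro} to the corresponding initial laws of Remark~\ref{r.initial}.
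\end{proof}

\appendix

\section{Uniqueness for the limiting equation}\label{s.pde}

By Proposition~\ref{p.known}(iii) and Theorem~\ref{t.mobility}, the matrix $\mathbf a(p):=\m(p)D^2\sigma(p)$ is continuous and uniformly elliptic, and~\eqref{e.pde} reads
\[
\partial_tu=\operatorname{tr}\bigl(\mathbf a(\nabla u)\nabla^2u\bigr)+\lambda\m(\nabla u).
\]
The right side is a continuous function of $(\nabla u,\nabla^2u)$ alone, so continuous viscosity sub- and supersolutions on $\T^d$ obey the comparison principle~\cite[Section 8]{CIL}. We call \emph{strong solution} an element of $H^1(0,T;L^2(\T^d))\cap L^2(0,T;H^2(\T^d))$ which solves~\eqref{e.pde} almost everywhere. Such a function belongs to $C([0,T];H^1(\T^d))$.

\begin{proposition}\label{p.unique}
Let $u$ be a strong solution with $u(0,\cdot)=u_0\in C^2(\T^d)$. Then $\nabla u$ is continuous on $[0,T]\times\T^d$, and $u$ is the viscosity solution with initial datum $u_0$.
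\end{proposition}

The proof combines the classical blow-up argument of partial regularity theory~\cite{GG} with a continuation in time.

\begin{proof}
We extend $u$ periodically to $\R^d$. Given a point $(t,y)$, we write $\mathcal C_R:=(t-R^2,t)\times B_R(y)$, and we denote by $(\nabla u)_R$ the average of $\nabla u$ over $\mathcal C_R$.

\smallskip
\emph{Step 1. Energy estimates.} For $p\in\R^d$, the function $\sigma_p(q):=\sigma(q)-\sigma(p)-D\sigma(p)\cdot(q-p)$ is comparable to $|q-p|^2$. Let $\eta$ be a Lipschitz weight on $\R^d$ which decays exponentially together with its gradient. The chain rule, justified by smooth approximation of $u$, gives
\[
\frac d{dt}\int\eta^2\sigma_p(\nabla u)=-\int\eta^2\Bigl(\frac{\partial_tu}{\m(\nabla u)}-\lambda\Bigr)\partial_tu-2\int\eta\nabla\eta\cdot\bigl(D\sigma(\nabla u)-D\sigma(p)\bigr)\partial_tu.
\]
Hence
\begin{equation}\label{e.energy}
\frac d{dt}\int\eta^2\sigma_p(\nabla u)+c\int\eta^2|\partial_tu|^2\leq C\int\bigl(|\nabla\eta|^2|\nabla u-p|^2+\eta^2\bigr).
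\end{equation}
For almost every time, we differentiate the equation $\nabla\cdot D\sigma(\nabla u)=\partial_tu/\m(\nabla u)-\lambda$ in the direction $e_k$ and test it with $\eta^2(\partial_ku-p_k)$. This gives
\[
\int\eta^2|\nabla^2u|^2\leq C\int\bigl(\eta^2|\partial_tu|^2+|\nabla\eta|^2|\nabla u-p|^2+\eta^2\bigr).
\]
With cutoffs in space and time, we obtain
\begin{equation}\label{e.cacc}
\fint_{\mathcal C_{R/2}}\bigl(|\partial_tu|^2+|\nabla^2u|^2\bigr)\leq\frac C{R^2}\fint_{\mathcal C_R}|\nabla u-p|^2+C.
\end{equation}

\emph{Step 2. Excess decay.} Let $\mathsf E(R):=R+\fint_{\mathcal C_R}|\nabla u-(\nabla u)_R|^2$. We claim that there exists $\theta\in(0,\frac18)$ and, for each $M<\infty$, an $\varepsilon>0$ such that, for every cylinder contained in $(0,T)\times\R^d$,
\begin{equation}\label{e.decay}
|(\nabla u)_R|\leq M\quad\text{and}\quad\mathsf E(R)\leq\varepsilon\qquad\Longrightarrow\qquad\mathsf E(\theta R)\leq\tfrac14\mathsf E(R).
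\end{equation}
If this fails for given $\theta$ and $M$, there are counterexamples with centers $(t_n,y_n)$ and radii $R_n$ such that $\varepsilon_n^2:=\mathsf E(R_n)\to0$ and $p_n:=(\nabla u)_{R_n}\to p$. Set
\[
v_n(s,x):=\frac{u(t_n+R_n^2s,\,y_n+R_nx)-R_np_n\cdot x-k_n}{R_n\varepsilon_n},
\]
where $k_n$ is chosen so that $v_n$ has mean zero on $\mathcal C:=(-\frac14,0)\times B_{1/2}$. Since $R_n\leq\varepsilon_n^2$,
\[
\partial_sv_n=\operatorname{tr}\bigl(\mathbf a(p_n+\varepsilon_n\nabla v_n)\nabla^2v_n\bigr)+O(\varepsilon_n).
\]
By~\eqref{e.cacc}, the functions $\nabla v_n$, $\nabla^2v_n$ and $\partial_sv_n$ are bounded by $C$ in $L^2(\mathcal C)$. By the Aubin--Lions lemma, a subsequence converges weakly to a function $v$, with $\nabla v_n\to\nabla v$ strongly in $L^2(\mathcal C)$. The coefficients converge to $\mathbf a(p)$ boundedly and in measure, so $\partial_sv=\operatorname{tr}(\mathbf a(p)\nabla^2v)$. Interior estimates for this constant-coefficient equation give $\limsup_n\mathsf E(\theta R_n)/\varepsilon_n^2\leq C\theta^2+\theta$. This is a contradiction if $\theta$ is small enough, independently of $M$.

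\smallskip
\emph{Step 3. Continuity of the gradient persists for a short time.} Suppose that $\nabla u(t_0,\cdot)$ is continuous for some $t_0<T$. For $t>t_0$ and $y\in\R^d$, we take
\[
R:=\sqrt{t-t_0},\qquad p:=\nabla u(t_0,y),\qquad\eta:=e^{-|\cdot-y|/R}.
\]
By~\eqref{e.energy} and Gr\"onwall's lemma,
\[
R+\fint_{\mathcal C_R}|\nabla u-p|^2\leq R+CR^2+CR^{-d}\int\eta^2|\nabla u(t_0,\cdot)-p|^2\leq\delta(R),
\]
where $\delta(R)$ does not depend on $y$ and tends to $0$ with $R$. If $R$ is small, we may iterate~\eqref{e.decay} with $M:=\|\nabla u(t_0,\cdot)\|_\infty+1$. By induction, for every $k\geq0$,
\[
\mathsf E(\theta^kR)\leq4^{-k}\delta(R),\qquad\bigl|(\nabla u)_{\theta^{k+1}R}-(\nabla u)_{\theta^kR}\bigr|\leq C2^{-k}\delta(R)^{1/2},\qquad\bigl|(\nabla u)_{\theta^kR}-p\bigr|\leq C\delta(R)^{1/2}.
\]
The averages $(\nabla u)_{\theta^kR}$ are continuous functions of $(t,y)$. They converge uniformly as $k\to\infty$, and their limit is $\nabla u$ by the Lebesgue differentiation theorem. The last inequality gives continuity at $t=t_0$. Thus $\nabla u$ is continuous on $[t_0,t_1]\times\T^d$ for some $t_1>t_0$.

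\smallskip
\emph{Step 4. The conclusion.} Let $T^*$ be the supremum of the times $s\leq T$ such that $\nabla u$ is continuous on $[0,s]\times\T^d$. By Step~3, $T^*>0$. For $s<T^*$, the function $u$ solves on $(0,s)\times\T^d$ a linear uniformly parabolic equation with continuous coefficients, bounded right side and $C^2$ initial datum. For each $q\in(1,\infty)$, this problem has exactly one solution with $\partial_tu,\nabla^2u\in L^q$; see~\cite{Krylov}. Hence $u$ has this regularity for every $q<\infty$, and is therefore a viscosity solution~\cite{CKS} on $(0,T^*)\times\T^d$.

For $A$ large, $u_0+At$ is a supersolution and $u_0-At$ is a subsolution. Comparing $u$ with these functions, and then with its own time translates, gives $|\partial_tu|\leq A$ on $(0,T^*)$. So $F:=\nabla\cdot D\sigma(\nabla u)$ is bounded there. For almost every $t<T^*$ we have $\nabla\cdot(D^2\sigma(\nabla u)\nabla\partial_ku)=\partial_kF$. The De Giorgi--Nash estimate~\cite[Theorem 8.24]{GT} then bounds $\nabla u(t,\cdot)$ in a H\"older space, uniformly in $t$. Since $u\in C([0,T];H^1)$, it follows that $\nabla u$ is continuous on $[0,T^*]\times\T^d$. By Step~3, $T^*=T$. The comparison principle completes the proof.
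\end{proof}

\end{document}
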